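\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\boldsymbol S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\dg}{\mathfrak D_0}
\newcommand{\Li}{\mathrm{Lip}}
\newcommand{\CL}{\mathrm{CL}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Pf}{\noindent{\bf Proof. }}
\newcommand{\bl}{$\blacksquare$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp estimates for functions of normal operators]{Functions of perturbed normal operators: sharp estimates and a criterion for commutator Lipschitzness}
\author{Claude}
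\date{Autonomous unpublished manuscript}

\begin{abstract}
It was proved in \cite{APPS} that functions in the Besov class $B^1_{\infty1}(\R^2)$ are operator Lipschitz, and that a function with modulus of continuity $\omega$ has operator modulus of continuity at most $\const\omega_*$, where $\omega_*(\delta)=\delta\int_\delta^\infty\omega(t)t^{-2}dt$. We strengthen both theorems. The Besov condition is replaced with a strictly weaker pointwise Dini condition. For normal operators $N_1,N_2$ and a contraction $R$ we show that $\|f(N_1)R-Rf(N_2)\|\le\const\|f\|_{\Lambda_\omega}\omega_*(\|N_1R-RN_2\|)$, with no assumption on $N_1^*R-RN_2^*$, and we show that $\omega_*$ is optimal for every $\omega$. This answers questions of Aleksandrov and Peller. We also find a necessary and sufficient condition for a function on an arbitrary closed subset of the plane to be commutator Lipschitz. In particular, it characterizes the operator Lipschitz functions on the line and on the circle.
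\end{abstract}

\maketitle

\begin{center}{\Large Contents}\end{center}
\begin{enumerate}
\item[1.] Introduction \dotfill\pageref{In}
\item[2.] Schur multipliers \dotfill\pageref{Sm}
\item[3.] Operator Lipschitzness under a pointwise Dini condition \dotfill\pageref{Di}
\item[4.] Quasicommutators and arbitrary moduli of continuity \dotfill\pageref{Qu}
\item[5.] Sharpness of the estimates \dotfill\pageref{Sh}
\item[6.] A criterion for commutator Lipschitzness \dotfill\pageref{Cr}
\item[7.] Proof of the right-hand inequality in Theorem \ref{trace} \dotfill\pageref{Pr}
\item[] References \dotfill\pageref{bibl}
\end{enumerate}

\section{\bf Introduction}\label{In}

Our aim is to strengthen the principal results of Aleksandrov, Peller, Potapov and Sukochev \cite{APPS} on perturbations of functions of normal operators, and to determine how far such results can go.

A continuous function $f$ on a closed set $\fF\subset\C$ is called {\it commutator Lipschitz} if
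$$
\|f(N_1)R-Rf(N_2)\|\le\const\|N_1R-RN_2\|
$$
for all normal operators $N_1,N_2$ with spectra in $\fF$ and all bounded $R$. The best constant is denoted by $\|f\|_{\CL(\fF)}$. If the inequality is required only for $R=I$, then $f$ is called {\it operator Lipschitz}. On the line and on the circle the two classes coincide, see the survey \cite{AP4}.

Peller \cite{Pe1}, \cite{Pe2} showed that on the line membership in $B^1_{\infty1}$ is sufficient for operator Lipschitzness, while local membership in $B^1_{11}$ is necessary. Weaker sufficient conditions are due to Arazy, Barton and Friedman \cite{ABF} and to Aleksandrov, see \cite{AP4}. As far as we know, the only necessary and sufficient conditions available so far are operator-theoretic reformulations, such as the requirement that the divided difference be a Schur multiplier.

For functions on the whole plane it was proved in \cite{APPS} (Theorems 7.2 and 8.2) that
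\begin{equation}\label{old1}
\|f(N_1)-f(N_2)\|\le\const\|f\|_{B^1_{\infty1}(\R^2)}\|N_1-N_2\|
\end{equation}
and that for every modulus of continuity $\omega$,
\begin{equation}\label{old2}
\|f(N_1)-f(N_2)\|\le\const\|f\|_{\Lambda_\omega}\,\omega_*\big(\|N_1-N_2\|\big).
\end{equation}
Here
$$
\|f\|_{\Lambda_\omega}=\sup_{x\ne y}\frac{|f(x)-f(y)|}{\omega(|x-y|)},\qquad
\omega_*(\delta)=\delta\int_\delta^\infty\frac{\omega(t)}{t^2}\,dt .
$$
For H\"older functions of order $\alpha\in(0,1)$ the constant in \eqref{old2} is of order $(1-\alpha)^{-1}$. The self-adjoint case of \eqref{old2} goes back to \cite{AP1}. Both estimates were extended to commuting tuples in \cite{NP}, and further operator Lipschitz functions on the plane were produced in \cite{A} by means of M\"obius transformations.

The versions of \eqref{old2} for quasicommutators in \cite{APPS} involve both $N_1R-RN_2$ and $N_1^*R-RN_2^*$. Aleksandrov and Peller \cite{AP3} removed the second operator at the price of replacing $\omega_*$ with $(\omega_*)_*$ and $(1-\alpha)^{-1}$ with $(1-\alpha)^{-2}$. They asked whether this loss can be avoided. The sharpness of \eqref{old2} was left open in \cite{AP2} and \cite{AP3}. The lower bounds found there are $\delta\sqrt{\log(2/\delta)}$ for bounded Lipschitz functions, against the upper bound $\delta\log(2/\delta)$, and $(1-\alpha)^{-1/2}$ for the H\"older constant.

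In \S\,\ref{Di} we prove that a Lipschitz function $f$ on $\C$ is operator Lipschitz provided
\begin{equation}\label{dini}
[f]=\sup_{z\in\C}\int_0^\infty\beta_f(z,r)\,\frac{dr}r<\infty,\qquad
\beta_f(z,r)=\frac1r\,\min_\ell\max_{|\zeta-z|\le r}|f(\zeta)-\ell(\zeta)|,
\end{equation}
where $\ell$ runs over the affine functions $a+b\zeta+c\bar\zeta$. Every function in $B^1_{\infty1}(\R^2)$ satisfies \eqref{dini}, but not conversely.

In \S\,\ref{Qu} we show that
\begin{equation}\label{new2}
\|f(N_1)R-Rf(N_2)\|\le\const\|f\|_{\Lambda_\omega}\|R\|\,\omega_*\!\left(\frac{\|N_1R-RN_2\|}{\|R\|}\right),
\end{equation}
and that the same is true for the averages of singular values. Thus the loss in \cite{AP3} can be avoided.

In \S\,\ref{Sh} we construct, for every $\omega$, a single function on $\R$ for which \eqref{old2} is attained, up to an absolute constant, at all scales. Hence \eqref{old2} and \eqref{new2} cannot be improved.

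Sections \ref{Cr} and \ref{Pr} are devoted to a necessary and sufficient condition. For every closed set $\fF\subset\C$ we prove that
$$
\|f\|_{\CL(\fF)}\asymp\|f\|_{\Li}+\sup_\mu\gamma_f(\mu).
$$
Here $\mu$ runs over finitely supported probability measures on $\fF$. The quantity $\gamma_f(\mu)$ is obtained by cutting $\mu$ repeatedly along discs and adding up the local $L^2$ oscillations of the divided difference of $f$ on the pieces. On the line and on the circle this describes the operator Lipschitz functions. We do not obtain such a description of the operator Lipschitz functions on the whole plane, where our condition \eqref{dini} is only sufficient.

The auxiliary facts are collected in \S\,\ref{Sm}. The letter $C$ stands for absolute constants, and $B(a,r)$ is the closed disc with centre $a$ and radius $r$.

\section{\bf Schur multipliers}\label{Sm}

The singular values of an operator $T$ are denoted by $s_0(T)\ge s_1(T)\ge\dots$, and
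$$
\sigma_j(T)=\frac1{j+1}\sum_{i=0}^js_i(T).
$$
Each $\sigma_j$ is a norm, and $\sigma_j(T)\le\sigma_0(T)=\|T\|$. Normal operators may be unbounded; the boundedness of $N_1R-RN_2$ is understood as in \cite[\S\,10]{APPS}.

Let $X\subset\C$ be finite. We identify functions on $X\times X$ with operators on $\ell^2(X)$ and write $\Phi\star T$ for the entrywise product. The norm of the map $T\mapsto\Phi\star T$ is denoted by $\|\Phi\|_\fM=\|\Phi\|_{\fM(X)}$. This map has the same norm on $\bS_1$, and
\begin{equation}\label{schur}
\|\Phi\|_\fM=\min_{a,b}\,\max_x\|a(x)\|\max_y\|b(y)\|
=\max_{\xi,\eta}\big\|\{\xi_x\Phi(x,y)\eta_y\}\big\|_{\bS_1}.
\end{equation}
The minimum is over all representations $\Phi(x,y)=(a(x),b(y))$ with vectors in a Hilbert space, and the maximum is over unit vectors in $\ell^2(X)$; see \cite[Ch.~5]{Pi2} and \cite[Ch.~II]{AP4}. The norm $\|\cdot\|_\fM$ is submultiplicative. By Fourier inversion, if $h\in C_c^\infty(\C)$, then $\|h((x-y)/r)\|_\fM$ is bounded uniformly in $r>0$ and $X$.

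\begin{lem}\label{loc}
If $\Phi_i$ vanishes outside $U_i\times U_i$, then
$\big\|\sum_i\Phi_i\big\|_\fM\le\max_x\sum_{i:\,x\in U_i}\|\Phi_i\|_\fM$.
\end{lem}

\Pf Write $\Phi_i(x,y)=(a_i(x),b_i(y))$, where $a_i$ and $b_i$ vanish outside $U_i$ and $\|a_i(x)\|^2,\|b_i(y)\|^2\le\|\Phi_i\|_\fM$. Apply \eqref{schur} to $\bigoplus a_i$ and $\bigoplus b_i$. \bl

Put $(\dg f)(x,y)=(f(x)-f(y))/(x-y)$ for $x\ne y$ and $(\dg f)(x,x)=0$. Fix a smooth function $\chi$ on $\C$ such that $\chi(z)=1$ for $|z|\le1/2$ and $\chi(z)=0$ for $|z|\ge1$, and put
$$
\chi_k(x,y)=\chi(2^{-k}(x-y)),\qquad h(z)=\frac{\chi(z/2)-\chi(z)}z .
$$
Let $\mathscr D_k$ be the family of half-open dyadic squares of side $2^k$. For $Q\in\mathscr D_k$ we denote by $z_Q$ its centre, by $\hat Q$ its parent, and by $5Q$ the concentric square of side $5\cdot2^k$. Each point lies in $25$ of the squares $5Q$, $Q\in\mathscr D_k$. For a function $F$, put
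$$
H_Q[F](x,y)=\mathbf 1_Q(x)\big(F(x)-F(y)\big)2^{-k}h\big(2^{-k}(x-y)\big).
$$
This function vanishes outside $5Q\times5Q$, and for every constant $\lambda$,
\begin{equation}\label{HQ}
\|H_Q[F]\|_\fM\le C\,2^{-k}\sup_{5Q}|F-\lambda|,\qquad
\sum_{Q\in\mathscr D_k}H_Q[F]=(\chi_{k+1}-\chi_k)\,\dg F .
\end{equation}

We pass from matrices to operators by the discretization used in \cite{AP2} and \cite{AP3}. A {\it $\delta$-net} in $\fF$ is a locally finite set $\Gamma\subset\fF$ such that $\dist(z,\Gamma)\le\delta$ for all $z\in\fF$.

\begin{lem}\label{net}
Let $f$ be continuous on $\fF$, with $|f(x)-f(y)|\le\varepsilon$ for $|x-y|\le\delta$, and let $\Gamma$ be a $\delta$-net. Suppose that on every finite set $X\subset\Gamma$,
\begin{equation}\label{rep}
f(x)-f(y)=(x-y)\Phi_1(x,y)+(\bar x-\bar y)\Phi_2(x,y)
\end{equation}
with $\|\Phi_i\|_\fM\le m_i$. Then for normal operators with spectra in $\fF$,
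\begin{align*}
\sigma_j\big(f(N_1)R-Rf(N_2)\big)\le{}& m_1\sigma_j(N_1R-RN_2)+m_2\sigma_j(N_1^*R-RN_2^*)\\
&+2(\varepsilon+\delta m_1+\delta m_2)\|R\|.
\end{align*}
If $m_2=0$, no assumption on $N_1^*R-RN_2^*$ is needed.
\end{lem}

\Pf Take a Borel map $q:\fF\to\Gamma$ with $|q(z)-z|\le\delta$. Let $E_i$ be the spectral measure of $M_i=q(N_i)$, and let $P_i=E_i(X)$. The transformer
$$
T\mapsto\sum_{x,y\in X}\Phi(x,y)E_1(\{x\})TE_2(\{y\})
$$
has norm at most $\|\Phi\|_\fM$ in the operator norm and in $\bS_1$. By interpolation the same is true for each $\sigma_j$, see \cite[\S\S\,3, 4]{APPS}. Hence \eqref{rep} gives
\begin{align*}
\sigma_j\big(P_1(f(M_1)R-Rf(M_2))P_2\big)\le{}&m_1\sigma_j\big(P_1(M_1R-RM_2)P_2\big)\\
&+m_2\sigma_j\big(P_1(M_1^*R-RM_2^*)P_2\big).
\end{align*}
Replacing $M_i$ with $N_i$ costs at most $2(\varepsilon+\delta m_1+\delta m_2)\|R\|$. Now let $X$ exhaust $\Gamma$. Then $P_i\to I$ strongly, and the union of the ranges of the $P_i$ is a core for $f(N_i)$ and for its adjoint. The result follows. \bl

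In particular, we recover the known inequalities (see \cite[\S\,3]{AP3})
\begin{equation}\label{CL}
\|f\|_{\CL(\fF)}\le\sup_{X\subset\fF}\|\dg f\|_{\fM(X)}\le2\|f\|_{\CL(\fF)}.
\end{equation}
For the first one, let $\delta\to0$ in Lemma \ref{net}. For the second one, let $N$ be multiplication by $z$ on $\ell^2(X)$. Given $T$, put $R(x,y)=T(x,y)/(x-y)$ and $R(x,x)=0$. Then
\begin{equation}\label{RT}
NR-RN=T-\diag T,\qquad f(N)R-Rf(N)=\dg f\star T .
\end{equation}

\section{\bf Operator Lipschitzness under a pointwise Dini condition}\label{Di}

The quantities $\beta_f$ in \eqref{dini} are the functional version of the $\beta$-numbers of Jones \cite{J}. A condition in which the supremum over points stands outside the integral over scales was used in \cite{ABF} for functions of one variable.

\begin{thm}\label{thmD}
Let $f$ be a Lipschitz function on $\C$ with $[f]<\infty$. Then for all normal $N_1,N_2$, all bounded $R$ and all $j\ge0$,
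$$
\sigma_j\big(f(N_1)R-Rf(N_2)\big)\le C\big(\|f\|_\Li+[f]\big)\max\big\{\sigma_j(N_1R-RN_2),\sigma_j(N_1^*R-RN_2^*)\big\}.
$$
In particular, $\|f(N_1)-f(N_2)\|\le C(\|f\|_\Li+[f])\|N_1-N_2\|$.
\end{thm}

\Pf By Lemma \ref{net} with $\delta\to0$, it suffices to obtain \eqref{rep} on every finite set $X$ with $m_1,m_2\le C(\|f\|_\Li+[f])$.

For $Q\in\mathscr D_k$, put $\beta_Q=\beta_f(z_Q,2^{k+2})$. Let $\ell_Q(\zeta)=a_Q+b_Q\zeta+c_Q\bar\zeta$ be a best approximation to $f$ on the disc $B(z_Q,2^{k+2})$, which contains $5Q$. If $x\in5Q$ and $2^{k+3}\le r\le2^{k+4}$, then $\beta_Q\le4\beta_f(x,r)$. Since $5Q\subset5\hat Q$, it follows that
\begin{equation}\label{sumb}
\sum_{Q:\,x\in5Q}(\beta_Q+\beta_{\hat Q})\le C[f],\qquad x\in\C .
\end{equation}
Comparing $\ell_Q$ on $5Q$ with the constant $f(z_Q)$ and with $\ell_{\hat Q}$, we get
\begin{equation}\label{slope}
|b_Q|+|c_Q|\le C\|f\|_\Li,\qquad |b_Q-b_{\hat Q}|+|c_Q-c_{\hat Q}|\le C(\beta_Q+\beta_{\hat Q}).
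\end{equation}

Choose $p<q$ so that on $X\times X$ we have $\chi_q=1$, while $\chi_p=0$ off the diagonal. Put $b_k(x)=b_Q$ and $c_k(x)=c_Q$ for $x\in Q\in\mathscr D_k$. Multiply $f(x)-f(y)$ by $\sum_{k=p}^{q-1}(\chi_{k+1}-\chi_k)$ and write $f=(f-\ell_Q)+\ell_Q$ in the $k$th term. This gives \eqref{rep} with $\Phi_1=\Phi_0+\Phi_b$ and $\Phi_2=\Phi_c$, where
$$
\Phi_0=\sum_{k=p}^{q-1}\sum_{Q\in\mathscr D_k}H_Q[f-\ell_Q],\qquad
\Phi_b=\sum_{k=p}^{q-1}b_k(x)(\chi_{k+1}-\chi_k),
$$
and $\Phi_c$ is defined like $\Phi_b$. By \eqref{HQ}, \eqref{sumb} and Lemma \ref{loc}, $\|\Phi_0\|_\fM\le C[f]$. Summation by parts yields
$$
\Phi_b=b_q(x)\chi_q-b_p(x)\chi_p+\sum_{k=p}^{q-1}\sum_{Q\in\mathscr D_k}(b_Q-b_{\hat Q})\mathbf 1_Q(x)\chi_{k+1}.
$$
By \eqref{slope}, the first two terms have norm at most $C\|f\|_\Li$. The term indexed by $Q$ vanishes outside $5Q\times5Q$ and has norm at most $C(\beta_Q+\beta_{\hat Q})$. So Lemma \ref{loc} and \eqref{sumb} apply again. The same argument works for $\Phi_c$. \bl

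\noindent{\bf Remark.} Theorem \ref{thmD} contains \eqref{old1}. Indeed, let $f_n$ be the Littlewood--Paley pieces of $f\in B^1_{\infty1}(\R^2)$. By Taylor's formula and Bernstein's inequality,
$$
\beta_f(z,r)\le C\sum_{n\in\Z}\|f_n\|_{L^\infty}\min\{r^{-1},4^nr\}.
$$
Hence $\|f\|_\Li+[f]\le C\sum_n2^n\|f_n\|_{L^\infty}$.

The inclusion is strict. Take a smooth function $\psi$ supported in the unit disc with $\nabla\psi(0)\ne0$, and put
$$
f(z)=\sum_{k\ge3}4^{-k}\psi\big(4^k(z-2^{-k})\big).
$$
The terms have disjoint supports, and $f$ is Lipschitz. The $k$th term contributes at most $\const\min\{1,4^{-k}/d_k\}$ to the integral in \eqref{dini}, where $d_k$ is the distance from $z$ to its support. For each $z$ we have $d_k\ge2^{-k-3}$ for all but at most one $k$. Thus $[f]<\infty$. However, $\nabla f$ is discontinuous at $0$, whereas $B^1_{\infty1}(\R^2)\subset C^1(\R^2)$.

\section{\bf Quasicommutators and arbitrary moduli of continuity}\label{Qu}

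A modulus of continuity $\omega$ is a continuous, nondecreasing, subadditive function on $[0,\infty)$ that vanishes only at $0$. Since $\omega_*(\delta)=\int_1^\infty\omega(\delta t)t^{-2}dt$, the function $\omega_*$ is nondecreasing and subadditive, and $\omega\le\omega_*$.

\begin{thm}\label{thmQ}
Let $\omega$ be a modulus of continuity with $\omega_*<\infty$ and let $f\in\Lambda_\omega(\R^2)$. Suppose that $N_1,N_2$ are normal and that $R\ne0$ and $N_1R-RN_2$ are bounded. Then for all $j\ge0$,
$$
\sigma_j\big(f(N_1)R-Rf(N_2)\big)\le C\|f\|_{\Lambda_\omega}\|R\|\,\omega_*\!\left(\frac{\sigma_j(N_1R-RN_2)}{\|R\|}\right).
$$
\end{thm}

\Pf Let $\|f\|_{\Lambda_\omega}=\|R\|=1$. Take $\delta=2^p$, $p\in\Z$, and $\Gamma=\delta(\Z+\mathrm i\Z)$. On a finite subset of $\Gamma$ we have $\dg f=\sum_{k\ge p}\sum_{Q\in\mathscr D_k}H_Q[f]$. By \eqref{HQ} with $\lambda=f(z_Q)$ and Lemma \ref{loc},
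$$
\|\dg f\|_\fM\le C\sum_{k\ge p}2^{-k}\omega(2^k)\le C\,\frac{\omega_*(\delta)}\delta .
$$
Put $t=\sigma_j(N_1R-RN_2)$. Lemma \ref{net} with $\Phi_1=\dg f$, $\Phi_2=0$ and $\varepsilon=\omega(\delta)$ gives
$$
\sigma_j\big(f(N_1)R-Rf(N_2)\big)\le C\,\omega_*(\delta)(1+t/\delta).
$$
If $t>0$, choose $\delta\in[t,2t)$. If $t=0$, let $\delta\to0$. \bl

For $j=0$ this is \eqref{new2}. Taking $\omega(t)=t^\alpha$, we obtain the following result.

\begin{cor}\label{corH}
If $0<\alpha<1$ and $f\in\Lambda_\alpha(\R^2)$, then
$$
s_j\big(f(N_1)R-Rf(N_2)\big)\le\frac C{1-\alpha}\|f\|_{\Lambda_\alpha}\|R\|^{1-\alpha}\sigma_j(N_1R-RN_2)^\alpha,\qquad j\ge0.
$$
In particular, $N_1R-RN_2\in\bS_1$ implies that $f(N_1)R-Rf(N_2)\in\bS_{1/\alpha,\infty}$.
\end{cor}

For the last conclusion, the method of \cite[\S\,10]{APPS} also requires that $N_1^*R-RN_2^*\in\bS_1$.

\section{\bf Sharpness of the estimates}\label{Sh}

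For $f$ on $\R$, let $\Omega_f(\delta)$ be the supremum of $\|f(A)-f(B)\|$ over self-adjoint operators with $\|A-B\|\le\delta$. The construction below rests on the classical fact that an alternating martingale transform of length $n$ has norm of order $n$ on $L^\infty$.

\begin{thm}\label{thmS}
For every modulus of continuity $\omega$ there is a real function $f$ on $\R$ such that $\|f\|_{\Lambda_\omega}\le1$ and
$$
\Omega_f(\delta)\ge\omega_*(\delta)/2000\quad\mbox{for all}\quad\delta>0 .
$$
\end{thm}

\Pf Fix $\delta$ for the moment. Put $r_1=\delta$, and let $r_{k+1}$ be the least $r$ such that $\omega(r)=10\,\omega(r_k)$. If there is no such $r$, put $r_{k+1}=\infty$ and stop. By subadditivity, $r_{k+1}>9r_k$. Take $n$ with $r_n<\infty$. Let $X$ consist of the points $\sum_{k=1}^n\varepsilon_kr_k$ with digits $\varepsilon_k\in\{0,1\}$, and put
$$
g\Big(\sum_k\varepsilon_kr_k\Big)=\sum_k(-1)^k\varepsilon_k\,\omega(r_k).
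$$
Call a pair $x\ne y$ in $X$ a {\it $j$-pair} if $j$ is the largest index at which the digits of $x$ and $y$ differ. Each $x$ forms a $j$-pair with exactly $2^{j-1}$ points $y$. For a $j$-pair with $x>y$,
$$
\tfrac78r_j\le x-y\le\tfrac98r_j,\qquad
\tfrac89\omega(r_j)\le(-1)^j\big(g(x)-g(y)\big)\le\tfrac{10}9\omega(r_j).
$$
Therefore
\begin{equation}\label{sign}
(-1)^j(\dg g)(x,y)\ge\frac{\omega(r_j)}{2r_j},\qquad|g(x)-g(y)|\le3\omega(|x-y|).
\end{equation}
The second inequality remains true if we put $g=0$ outside $(-r_n,3r_n)$. Since $\omega(|x-y|)$ is a metric, $g$ extends to a real function on $\R$ with $\|g\|_{\Lambda_\omega}\le3$.

Let $E_m$ be the orthogonal projection on $\ell^2(X)$ that averages over the digits $\varepsilon_1,\dots,\varepsilon_m$, with $E_0=I$. The projections $E_m$ decrease, so
$$
T=\sum_{m=1}^n(-1)^m(E_{m-1}-E_m)
$$
is a real symmetric contraction. For a $j$-pair, $E_m(x,y)$ equals $2^{-m}$ if $m\ge j$ and $0$ otherwise. Hence
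$$
T(x,y)=(-1)^{j+1}2^{-j}(1+\theta_j),\qquad0\le\theta_j\le\tfrac12 .
$$
By \eqref{sign}, all off-diagonal entries of $W=\dg g\star T$ are negative. Applying $W$ to a constant vector, we find that
$$
\|W\|\ge\frac14\sum_{j=1}^n\frac{\omega(r_j)}{r_j}\ge\frac1{40}\int_\delta^{r_{n+1}}\frac{\omega(t)}{t^2}\,dt .
$$

Let $A$ be multiplication by $x$ on $\ell^2(X)$, and let $R$ be as in \eqref{RT}. Then $R^*=-R$, $\|AR-RA\|\le2$ and $g(A)R-Rg(A)=W$. The absolute row sums of $R$ are at most $\frac67\sum_jr_j^{-1}<\delta^{-1}$, so $\|R\|\le\delta^{-1}$. Put $B=e^{-\delta R/2}Ae^{\delta R/2}$. Then $\|A-B\|\le\delta$ and
$$
g(B)-g(A)=\int_0^{\delta/2}e^{-tR}We^{tR}\,dt .
$$
Since $\|e^{-tR}We^{tR}-W\|\le2t\delta^{-1}\|W\|$, we obtain
$$
\|g(B)-g(A)\|\ge\frac\delta4\|W\|\ge\frac\delta{160}\int_\delta^{r_{n+1}}\frac{\omega(t)}{t^2}\,dt .
$$

Now carry out this construction for all $\delta=2^i$, $i\in\Z$, and all admissible $n$. Translate the resulting countably many functions so that the intervals $[-r_n,3r_n]$ become disjoint. Their sum $F$ satisfies $\|F\|_{\Lambda_\omega}\le6$ and $\Omega_F(2^i)\ge\omega_*(2^i)/160$. Hence $\Omega_F(\delta)\ge\omega_*(\delta)/320$ for all $\delta$, and we can take $f=F/6$. \bl

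\begin{cor}
The best constants in Corollary \ref{corH} and in the operator H\"older inequality, for normal or for self-adjoint operators, are of exact order $(1-\alpha)^{-1}$. There is a bounded Lipschitz function $f$ on $\R$ such that $\Omega_f(\delta)\asymp\delta\log(2/\delta)$ for $0<\delta\le1$.
\end{cor}

\Pf Apply Theorems \ref{thmQ} and \ref{thmS} with $\omega(t)=t^\alpha$ and with $\omega(t)=\min\{t,1\}$. \bl

\section{\bf A criterion for commutator Lipschitzness}\label{Cr}

Let $f$ be a continuous function on a closed set $\fF\subset\C$. From now on all measures are nonnegative and have finite support in $\fF$. We define the {\it oscillation} of the divided difference with respect to $\nu$ by
$$
\varphi(\nu)=\inf_{a_i,b_i}\left(\iint\Big|(\dg f)(x,y)-\sum_{i=1}^4a_i(x)b_i(y)\Big|^2d\nu(x)\,d\nu(y)\right)^{1/2}.
$$
An equivalent expression without an infimum is given in \eqref{det} below.

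Fix a smooth function $\vartheta:\C\to[0,\pi/2]$ that equals $0$ for $|z|\le1$ and $\pi/2$ for $|z|\ge2$. Put
$$
w_{a,r}(z)=\cos^2\vartheta\big((z-a)/r\big),\qquad a\in\C,\quad r>0.
$$
To {\it cut} a measure $\nu$ means to replace it with the pair $w_{a,r}\nu$ and $(1-w_{a,r})\nu$. A {\it tree} over $\mu$ is a finite binary tree of measures with root $\mu$, in which the children of each vertex are obtained from it by a cut. A tree is {\it complete} if every leaf has at most one atom. Complete trees exist, because a cut with small $r$ splits off a single atom. Put
$$
\gamma_f(\mu)=\inf\Big\{\sum_{\nu\in\mathscr T}\varphi(\nu):\ \mathscr T\ \mbox{is a complete tree over}\ \mu\Big\}.
$$

\begin{thm}\label{crit}
For every closed set $\fF\subset\C$ and every continuous function $f$ on $\fF$,
$$
C^{-1}\|f\|_{\CL(\fF)}\le\|f\|_\Li+\sup_{\mu(\fF)=1}\gamma_f(\mu)\le C\|f\|_{\CL(\fF)} .
$$
In particular, a function on the line or on the circle is operator Lipschitz if and only if it is Lipschitz and $\gamma_f$ is bounded on probability measures.
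\end{thm}

The functional $\gamma_f$ is similar in form to the chaining functionals of Talagrand \cite{T}. A trace class criterion in terms of partitions and determinants, for a different class of operators, was obtained in \cite{LRW}; it suggested looking for a criterion of this kind.

Denote by $K_\nu$ the matrix with entries $\sqrt{\nu(\{x\})\nu(\{y\})}\,(\dg f)(x,y)$. Put
$$
s_j(\nu)=s_j(K_\nu),\qquad\tau_i(\nu)=\sum_{j\ge i}s_j(\nu).
$$
Then $\tau_i(\nu)$ is the $\bS_1$ distance from $K_\nu$ to the matrices of rank at most $i$, and $\varphi(\nu)^2=\sum_{j\ge4}s_j(\nu)^2$. If $0\le w\le1$, then $K_{w\nu}=\sqrt w\,K_\nu\sqrt w$. So $s_j$ and $\varphi$ do not increase along a tree.

Let $e_k$ be the $k$th elementary symmetric function of the numbers $s_j(\nu)^2$. Clearly,
\begin{equation}\label{sym}
e_5\le e_4\,\varphi(\nu)^2\le5e_5 .
\end{equation}
By the Cauchy--Binet formula this means that, with the convention $0/0=0$,
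\begin{equation}\label{det}
\varphi(\nu)^2\asymp\frac{I_5}{I_4},\qquad I_k=\int\Big|\det\big\{(\dg f)(x_i,y_j)\big\}_{i,j=1}^k\Big|^2d\nu^{\otimes2k}.
\end{equation}

Theorem \ref{crit} is a consequence of the following estimate for an individual measure.

\begin{thm}\label{trace}
For every $\mu$,
$$
C^{-1}\|K_\mu\|_{\bS_1}\le\|K_\mu\|_{\bS_2}+\gamma_f(\mu)\le C\|K_\mu\|_{\bS_1}.
$$
\end{thm}

\noindent{\bf Proof of Theorem \ref{crit}.} Given unit vectors $\xi,\eta$ in \eqref{schur}, consider the probability measure $\mu=(|\xi|^2+|\eta|^2)/2$. We see that $\|\dg f\|_{\fM(X)}$ lies between $S$ and $2S$, where $S$ is the supremum of $\|K_\mu\|_{\bS_1}$ over probability measures on $X$. For such measures $\|K_\mu\|_{\bS_2}\le\|f\|_\Li\le\|f\|_{\CL(\fF)}$. It remains to apply \eqref{CL} and Theorem \ref{trace}. \bl

We prove the left-hand inequality of Theorem \ref{trace} here and postpone the other one to \S\,\ref{Pr}. We combine a form of the IMS localization formula (see \cite{S}) with the fact that $(x-y)K_\nu(x,y)$ has rank at most $2$. The use of the latter property to bound singular values is familiar in numerical analysis, see \cite{BT}.

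Let $E_\nu$ be the matrix obtained from $K_\nu$ by deleting the first four terms of its singular value expansion. Thus
$$
\|E_\nu\|=s_4(\nu),\qquad\|E_\nu\|_{\bS_2}=\varphi(\nu),\qquad\|E_\nu\|_{\bS_1}=\tau_4(\nu).
$$
Given a cut $w=w_{a,r}$, put
$$
m(x,y)=1-\cos\Big(\vartheta\Big(\frac{x-a}r\Big)-\vartheta\Big(\frac{y-a}r\Big)\Big).
$$
Then for every matrix $E$,
\begin{equation}\label{ims}
E=\sqrt w\,E\sqrt w+\sqrt{1-w}\,E\sqrt{1-w}+m\star E .
\end{equation}

\begin{lem}\label{cut}
We have $\|m\star E_\nu\|_{\bS_1}\le Cs_4(\nu)$. Moreover, for $v=w$ and for $v=1-w$,
$$
\|\sqrt v\,E_\nu\sqrt v-E_{v\nu}\|_{\bS_1}\le16s_4(\nu).
$$
\end{lem}

\Pf The matrix $\sqrt v\,E_\nu\sqrt v-E_{v\nu}$ has rank at most $8$ and norm at most $2s_4(\nu)$. This proves the second assertion.

For the first one we may assume that $a=0$ and $r=1$. Put $p(x)=(1+|x|^2)^{-1/2}$ and
$$
E'(x,y)=p(x)(x-y)E_\nu(x,y)p(y).
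$$
Then $E'$ has rank at most $2+8$ and norm at most $2s_4(\nu)$, so $\|E'\|_{\bS_1}\le20s_4(\nu)$. We have $m\star E_\nu=\Phi\star E'$, where
$$
\Phi(x,y)=\frac{m(x,y)}{(x-y)p(x)p(y)},\qquad\Phi(x,x)=0.
$$
It remains to show that $\|\Phi\|_\fM\le C$. The function $\Phi$ vanishes outside the three rectangles
$$
\{|x|\le2,\ |y|>4\},\qquad\{|x|>4,\ |y|\le2\},\qquad\{|x|\le4,\ |y|\le4\}.
$$
On the first one $m$ depends only on $x$, and it suffices to expand $(x-y)^{-1}=-y^{-1}\sum_{n\ge0}(x/y)^n$. The second one is symmetric. On the third one $1/p$ is bounded, and with $F=e^{\mathrm i\vartheta}$ we have
$$
\frac{m(x,y)}{x-y}=\frac12\sum_{k\le3}\sum_{Q\in\mathscr D_k}\overline{\big(F(x)-F(y)\big)}\,H_Q[F](x,y).
$$
Since $F$ is Lipschitz, the term indexed by $Q\in\mathscr D_k$ has norm at most $C2^k$. Lemma \ref{loc} completes the proof. \bl

By \eqref{ims} and Lemma \ref{cut},
$$
\tau_4(\nu)\le\tau_4(w\nu)+\tau_4((1-w)\nu)+C\varphi(\nu).
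$$
Sum these inequalities over a complete tree. Since $\tau_4$ vanishes at the leaves, we get $\tau_4(\mu)\le C\gamma_f(\mu)$. Also $\|K_\mu\|_{\bS_1}\le2\|K_\mu\|_{\bS_2}+\tau_4(\mu)$. This proves the left-hand inequality in Theorem \ref{trace}.

\section{\bf Proof of the right-hand inequality in Theorem \ref{trace}}\label{Pr}

Put $\Psi=\tau_0+\dots+\tau_4$. We shall see that cutting never increases the total value of $\Psi$. We then show that a bounded number of cuts can be chosen so that either the total value of $\varphi$ grows, or that of $\Psi$ drops, by a fixed multiple of $\varphi(\nu)$.

Fix a measure $\nu$ with $\varphi(\nu)>0$, and write $X=\supp\nu$, $s=s_4(\nu)$, $\varphi=\varphi(\nu)$.

\begin{lem}\label{expand}
There is an absolute constant $D\ge1$ such that if $\varphi\ge Ds$, then for some cut $w$,
$$
\varphi(w\nu)+\varphi((1-w)\nu)\ge1.02\,\varphi .
$$
\end{lem}

\Pf Put $E=E_\nu$. Let $\lambda$ be the measure on $X$ with masses
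$$
\lambda(\{x\})=\frac12\sum_y\big(|E(x,y)|^2+|E(y,x)|^2\big).
$$
Its total mass is $\varphi^2$. Its atoms are at most $s^2$, which is less than $\varphi^2/200$ if $D$ is large. Let $B=B(a,r)$ be a disc of least radius with $\lambda(B)\ge\varphi^2/200$; then $r>0$. The disc $B(a,2r)$ can be covered by $100$ discs of radius $r/2$, so its complement $U$ satisfies $\lambda(U)\ge\varphi^2/2$.

Take $w=w_{a,r}$. The Cauchy--Schwarz inequality gives
$$
\|w\|_{L^2(\lambda)}\|1-w\|_{L^2(\lambda)}\ge\sqrt{\lambda(B)\lambda(U)}+\int w(1-w)\,d\lambda .
$$
Hence
$$
\big(\|w\|_{L^2(\lambda)}+\|1-w\|_{L^2(\lambda)}\big)^2\ge\varphi^2+2\sqrt{\lambda(B)\lambda(U)}\ge1.1\,\varphi^2 .
$$
Let $v$ be $w$ or $1-w$. Since $(v(x)-v(y))^2\le2m(x,y)$, Lemma \ref{cut} shows that
\begin{align*}
\|\sqrt v\,E\sqrt v\|^2_{\bS_2}&\ge\|v\|^2_{L^2(\lambda)}-\sum_{x,y}m(x,y)|E(x,y)|^2\\
&\ge\|v\|^2_{L^2(\lambda)}-\|m\star E\|_{\bS_1}\|E\|\ge\|v\|^2_{L^2(\lambda)}-Cs^2 .
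\end{align*}
By the second part of that lemma, $\varphi(v\nu)\ge\|v\|_{L^2(\lambda)}-Cs$. So the sum in question is at least $\sqrt{1.1}\,\varphi-Cs$, and it remains to take $D$ large. \bl

Write the singular value expansion in the form $K_\nu=\sum_{k\ge0}u_kv_k^*$. Here $\{u_k\}$ and $\{v_k\}$ are orthogonal systems in $\ell^2(X)$ and $\|u_k\|^2=\|v_k\|^2=s_k(\nu)$. A {\it weight} is a function $w:X\to[0,1]$. For a weight $w$, put
$$
(u,v)_w=\sum_xw(x)u(x)\overline{v(x)},\qquad t_k(w)=\tfrac12\big(\|u_k\|_w^2+\|v_k\|_w^2\big),
$$
$$
G_i(w)=\sum_{k\ge i}t_k(w)-\tau_i(w\nu),\qquad G=G_0+\dots+G_4 .
$$
If a finite family of weights $w$ has sum $1$, then
\begin{equation}\label{gain}
\Psi(\nu)-\sum_w\Psi(w\nu)=\sum_wG(w).
\end{equation}

\begin{lem}\label{orth}
For every weight $w$ we have $G(w)\ge0$, and for $0\le j<k\le4$,
$$
|(u_k,u_j)_w|\le\sqrt{2G(w)}\,\|u_j\|_w,\qquad\|u_k\|_w\le\|u_j\|_w+4\sqrt{G(w)} .
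$$
\end{lem}

\Pf Let $S$ be a set of $i$ indices. Let $d_l$ be the distance in $\|\cdot\|_w$ from $u_l$ to the span of $\{u_j\}_{j\in S}$, and let $P$ be the orthogonal projection onto the span of $\{\sqrt w\,u_j\}_{j\in S}$. Then
\begin{equation}\label{S}
\tau_i(w\nu)\le\|(I-P)K_{w\nu}\|_{\bS_1}\le\sum_{l\notin S}d_l\|v_l\|_w\le\sum_{l\notin S}t_l(w).
\end{equation}

Take $S=\{0,\dots,k-1\}$. Then \eqref{S} gives $G_k\ge\frac12(\|u_k\|_w^2-d_k^2)\ge0$. Since $\|u_k\|_w^2-d_k^2$ is the squared norm of the projection of $u_k$ onto the span of $u_0,\dots,u_{k-1}$, the first inequality follows.

Take $S=\varnothing$. Then $G_0\ge\frac12(\|u_l\|_w-\|v_l\|_w)^2$ for every $l$. Hence $\|u_l\|_w$ differs from $\sqrt{t_l}$ by at most $\sqrt{2G}$.

Take $S=\{0,\dots,j-1\}\cup\{k\}$. Then $G_{j+1}\ge t_k-t_j$. Therefore
$\|u_k\|_w\le\|u_j\|_w+(1+2\sqrt2)\sqrt G$. \bl

In the next three lemmas we assume that $\varphi\le Ds$. The first of them uses volume sampling \cite{DRVW} and Maurey's empirical method \cite{Pi1}.

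\begin{lem}\label{cols}
There are an absolute constant $n$, a nonempty set $Y\subset X$ of at most $n$ points, and vectors $g_0,\dots,g_4$ in the span of the columns of $K_\nu$ indexed by $Y$, such that
$$
\sum_{k=0}^4\|u_k-g_k\|^2\le10^{-5}s .
$$
\end{lem}

\Pf For a set $S$ of four columns, let $V_S$ be their Gram determinant and $P_S$ the projection onto their span. Then
$$
\sum_SV_S=e_4,\qquad\sum_SV_S\|(I-P_S)K_\nu\|_{\bS_2}^2=5e_5 .
$$
By \eqref{sym}, there is an $S$ such that the columns $\kappa_y$ of $(I-P_S)K_\nu$ satisfy $\sum_y\|\kappa_y\|^2\le5\varphi^2$.

Let $k\le4$ and $s_k=s_k(\nu)$. Since $K_\nu v_k=s_ku_k$, we have $(I-P_S)u_k=s_k^{-1}\sum_yv_k(y)\kappa_y$. Choose $y$ at random with probability $|v_k(y)|^2/s_k$. The random vector $\kappa_y/\overline{v_k(y)}$ has mean $(I-P_S)u_k$, and its second moment is at most $5\varphi^2/s_k\le5D^2s$. So some average of $l$ samples is within squared distance $5D^2s/l$ of the mean. Adding $P_Su_k$ to this average, we obtain $g_k$. It suffices to take $l\ge25\cdot10^5D^2$ and $n=4+5l$. \bl

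For a weight $w$, put
$$
\Delta(w)=\sqrt{G(w)}+\Big(\sum_{k=0}^4\|u_k-g_k\|_w^2\Big)^{1/2}.
$$

\begin{lem}\label{riesz}
Let $k\le4$ and suppose that $\|u_k\|_w>100\Delta(w)$. Then $\|g_j\|_w\ge0.95\|u_k\|_w$ for $j\le k$, and for all scalars $\xi_j$,
$$
\Big\|\sum_{j\le k}\xi_jg_j\Big\|_w^2\ge\frac12\sum_{j\le k}|\xi_j|^2\|g_j\|_w^2 .
$$
\end{lem}

\Pf Write $\Delta=\Delta(w)$. By Lemma \ref{orth}, $\|g_j\|_w\ge\|u_k\|_w-5\Delta\ge0.95\|u_k\|_w\ge95\Delta$ for $j\le k$. For $i<j\le k$ the same lemma gives
$$
|(g_j,g_i)_w|\le(\sqrt2+1)\Delta\|u_i\|_w+\Delta\|g_j\|_w\le0.04\,\|g_i\|_w\|g_j\|_w .
$$
So the normalized Gram matrix is at least $(1-4\cdot0.04)I$. \bl

\begin{lem}\label{drop}
There is an absolute constant $n_0$ and a tree over $\nu$ with at most $n_0$ cuts whose leaves $w\nu$ satisfy $\sum_wG(w)\ge10^{-5}s$.
\end{lem}

\Pf {\it Step 1: polynomial relations.} For $x\in X\setminus Y$ we have
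$$
g_k(x)=\sqrt{\nu(\{x\})}\,\frac{p_k(x)+q_k(x)f(x)}{\prod_{y\in Y}(x-y)},
$$
where $p_k,q_k$ are polynomials of degree less than $n$. Any three of the pairs $(p_k,q_k)$ satisfy a nontrivial linear relation with polynomial coefficients of degree at most $2n$, because this is a system of $6n$ linear equations in $6n+3$ unknowns. So there are nonzero triples of such polynomials $b=(b_0,b_1,b_2)$ and $c=(c_2,c_3,c_4)$ with
\begin{equation}\label{rel}
\sum_{k=0}^2b_kg_k=0,\qquad\sum_{k=2}^4c_kg_k=0\qquad\mbox{on}\quad X\setminus Y .
\end{equation}
Let $Z$ consist of $Y$ and the zeros of those $b_k$ that do not vanish identically. Then $Z$ has at most $7n$ points. Put $d(x)=\dist(x,Z)$.

\smallskip
{\it Step 2: small discs.} Fix $\epsilon>0$ with $(1+2\epsilon)^{2n}\le1.1$. Call a disc $B(a,r)$ {\it small} if $0<r\le\epsilon\,d(a)$. In this case $B(a,2r)$ does not meet $Z$, and $|b_k(x)-b_k(a)|\le|b_k(a)|/10$ on it. We claim that
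\begin{equation}\label{small}
\|u_k\|_w\le104\Delta(w),\qquad k=2,3,4,
\end{equation}
whenever $w$ is supported at one point or in the double $B(a,2r)$ of a small disc.

In the first case $g_0,g_1,g_2$ are linearly dependent with respect to $\|\cdot\|_w$. In the second case $b(a)\ne0$, and by \eqref{rel},
$$
\Big\|\sum_{k\le2}b_k(a)g_k\Big\|_w^2\le\frac3{100}\sum_{k\le2}|b_k(a)|^2\|g_k\|_w^2 .
$$
In both cases the conclusion of Lemma \ref{riesz} with $k=2$ is impossible. So $\|u_2\|_w\le100\Delta(w)$, and \eqref{small} follows from Lemma \ref{orth}.

If $G(w_{a,r})\ge s$ for some small disc $B(a,r)$, this single cut proves the lemma. We may therefore assume that $\Delta(w_{a,r})\le2\sqrt s$ for all small discs. Put $\rho(x)=\sum_{k=2}^4|g_k(x)|^2$. Then \eqref{small} shows that
\begin{equation}\label{diff}
\sum_{x\in X\cap B}\rho(x)\le Cs\quad\mbox{for every small disc}\ B .
\end{equation}

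{\it Step 3: annuli.} Let $a\in Z$. Expand $c(x)=\sum_{l=0}^{2n}\mathbf c_l(x-a)^l$ with $\mathbf c_l\in\C^3$. Call $t>0$ {\it critical} for $a$ if $t=|z-a|$ for some $z\in Z$, or if $|\mathbf c_l|t^l=|\mathbf c_{l'}|t^{l'}\ne0$ for some $l\ne l'$. There are at most $C$ critical values. They divide $(0,\infty)$ into intervals $(r_-,r_+)$ with $0\le r_-<r_+\le\infty$.

On such an interval one term $|\mathbf c_l|t^l$ is the largest. The ratio of any other term to it is at most $\max\{r_-/t,\,t/r_+\}$. Put $(\xi_2,\xi_3,\xi_4)=\mathbf c_l/|\mathbf c_l|$ and $g=\sum_{k=2}^4\xi_kg_k$. By \eqref{rel}, for $x\in X$ with $t=|x-a|\in(r_-,r_+)$,
$$
|g(x)|^2\le4n^2\max\{r_-/t,\,t/r_+\}^2\rho(x).
$$
Let $M\ge2$ be a constant to be chosen later, and consider the annulus
$$
A=\{x:\ Mr_-<|x-a|<r_+/M\}.
$$
On $A$ we have $d(x)\ge|x-a|/2$. So each ring $A\cap\{t\le|x-a|\le2t\}$ is covered by at most $C$ small discs. Using \eqref{diff} and summing a geometric series over dyadic $t$, we get
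\begin{equation}\label{ann}
\sum_{x\in X\cap A}|g(x)|^2\le CM^{-2}s,
\end{equation}
where $C$ does not depend on $M$. Moreover, Lemma \ref{riesz} with $k=4$ shows that for every weight $w$,
\begin{equation}\label{ann2}
\|u_4\|_w^2\le10^4\Delta(w)^2+3\|g\|_w^2 .
\end{equation}

{\it Step 4: the tree.} We use the following cuts.
\begin{enumerate}
\item[(i)] For each $a\in Z$, a cut that equals $1$ at $a$ and $0$ on $X\setminus\{a\}$.
\item[(ii)] For each annulus of Step 3, the cuts $w_{a,Mr_-}$ and $w_{a,r_+/(2M)}$. If $r_-=0$, the first one is replaced with the cut from (i). If $r_+=\infty$, the second one is omitted.
\item[(iii)] The cuts $w_{a',r}$ for a family of small discs $B(a',r)$ that covers the sets
$$
\{x:\ t/(2M)<|x-a|=d(x)<2Mt\},\qquad a\in Z,\quad t\ \mbox{critical for}\ a.
$$
\end{enumerate}
The number of these cuts can be bounded in terms of $M$ alone. Apply them one after another to all the pieces obtained so far. The leaves of the resulting tree are $w\nu$, where $w$ is a product containing, for each cut $v$, one of the factors $v$ and $1-v$. These weights $w$ have sum $1$.

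Suppose that $w(x)>0$ for some $x\in X$. If $x\in Z$, then $w$ contains the cut (i) as a factor, so it is supported at $x$. If $x$ lies in a disc from (iii), then $w$ contains the corresponding cut as a factor, so it is supported in the doubled disc. Otherwise, let $a$ be a point of $Z$ nearest to $x$. Then $2Mr_-\le|x-a|\le r_+/(2M)$ for one of the intervals $(r_-,r_+)$. At $x$ the inner cut from (ii) equals $0$ and the outer one equals $1$. This determines the corresponding factors of $w$, and so $w$ is supported in $A$.

Now add up \eqref{small} for the weights of the first two types and \eqref{ann2} for those of the third type. There are at most $C$ annuli, so by \eqref{ann} and Lemma \ref{cols},
$$
s=\sum_w\|u_4\|_w^2\le2\cdot104^2\Big(\sum_wG(w)+10^{-5}s\Big)+CM^{-2}s .
$$
Choose $M$ so that $CM^{-2}\le1/4$. Since $2\cdot104^2\cdot10^{-5}<1/4$, we obtain $\sum_wG(w)\ge10^{-5}s$. \bl

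\noindent{\bf End of the proof of Theorem \ref{trace}.} Put
$$
V(\nu)=2\cdot10^5D\,\Psi(\nu)-\varphi(\nu).
$$
Then $0\le V(\nu)\le C\|K_\nu\|_{\bS_1}$. Over every $\nu$ there is a tree with at most $n_0$ cuts whose leaves $\nu_i$ satisfy
\begin{equation}\label{bell}
V(\nu)-\sum_iV(\nu_i)\ge\varphi(\nu)/50 .
\end{equation}
Indeed, if $\varphi(\nu)=0$, no cuts are needed. If $\varphi(\nu)>Ds_4(\nu)$, we use Lemma \ref{expand}, \eqref{gain} and the inequality $G\ge0$. In the remaining case, Lemma \ref{drop} and \eqref{gain} show that the left-hand side of \eqref{bell} is at least $2Ds_4(\nu)-\varphi(\nu)\ge\varphi(\nu)$.

Attach such a tree to $\mu$, then to each of its leaves, and so on. Let $\Sigma_k$ be the sum of $\varphi$ over the leaves after $k$ rounds, with $\Sigma_0=\varphi(\mu)$. By \eqref{bell},
$$
\sum_{k\ge0}\Sigma_k\le50V(\mu).
$$
In particular, $\Sigma_k\to0$. Stop after $k$ rounds and complete the tree by splitting off the atoms of each leaf one at a time. This takes at most $J$ cuts per leaf, where $J$ is the number of atoms of $\mu$. Since $\varphi$ does not increase along the tree and vanishes at the final leaves,
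$$
\gamma_f(\mu)\le n_0\sum_{i<k}\Sigma_i+J\Sigma_k .
$$
Letting $k\to\infty$, we obtain $\gamma_f(\mu)\le50n_0V(\mu)\le C\|K_\mu\|_{\bS_1}$. Finally, $\|K_\mu\|_{\bS_2}\le\|K_\mu\|_{\bS_1}$. \bl

\end{document}
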